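\documentclass[12pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}[Definition]{Remark}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Corollary}[Definition]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Hn}{\mathcal{H}^n}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\divergence}{div}

\begin{document}

\title{Eventual smoothness for mean convex mean curvature flow in dimension eight via Hardt--Simon barriers}
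\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that the mean curvature flow of a mean convex domain in an arbitrary closed Riemannian $8$-manifold is smooth after a finite time.
White's theory gives this up to dimension $7$, where the limiting minimal hypersurface is smooth.
In dimension $8$ the limit may be singular. We show that the flow forms each singularity of the limit only in infinite time, by shrinking a leaf of the Hardt--Simon foliation of the tangent cone.
This local statement holds at isolated conical singularities in every dimension and needs no symmetry, strict stability or strict minimality.
For strictly stable and strictly minimizing cones we also determine the exponential rate of curvature growth.
\end{abstract}

\section{Introduction}

\noindent The mean curvature flow of mean convex domains is among the best understood geometric flows with singularities.
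Its finite-time singularities are small in dimension and are modelled on spheres and cylinders \cite{White2000,White2003,HH2018}.
In a closed Riemannian manifold the flow need not become extinct, and one has to understand its behavior as $t\to\infty$.
White \cite{White2000} proved that it then converges to a stable minimal hypersurface $\Sigma$, smoothly away from the singular set of $\Sigma$.
If the ambient dimension is at most $7$, this set is empty, so the flow is smooth after a finite time.
From dimension $8$ on, $\Sigma$ can be singular. White's theorem then leaves open whether the flow keeps developing singularities at arbitrarily late times, and what it looks like near the singular points of $\Sigma$.

\noindent The purpose of this paper is to answer both questions in dimension $8$.
We show that, for every metric and every mean convex initial domain, the set of singular times is bounded.
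Near a singular point $p$ of $\Sigma$, the flow divided by its distance $\lambda(t)$ from $p$ converges smoothly to a leaf of the Hardt--Simon foliation \cite{HS1985} of the tangent cone.
Thus every singularity of $\Sigma$ is an infinite-time singularity of a classical flow.
If the tangent cones are strictly stable and strictly minimizing, the curvature near $p$ grows like $\exp\big(\frac{\omega}{1-\gamma}t+o(t)\big)$.
Here $\omega$ is the bottom of the spectrum of the second variation of $\Sigma$, and $\gamma<0$ is the decay exponent of the leaf.

\noindent Earlier work related to these questions falls into three groups.
The first avoids singular limits by perturbation.
For generic metrics in dimension $8$, closed stable minimal hypersurfaces are smooth \cite{LW2025}, so that White's theorem applies. Static mean convex smoothings of minimizing cones were constructed in \cite{Wang2024}.
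The second group constructs particular flows.
Vel\'azquez \cite{Velazquez1994} found symmetric flows that shrink a Hardt--Simon leaf in finite time.
Infinite-time singularities were constructed with multiplicity two in \cite{CS2024} and for Lagrangian flows in \cite{STW2024}.
For semilinear heat equations, rates of convergence to a singular steady state were computed in \cite{DGLV1998}.
The third group consists of one-sided Liouville theorems.
These are known for minimizing hypersurfaces on one side of a cone \cite{HS1985,ES2024}, for ancient flows on one side of a smooth compact or asymptotically conical shrinker \cite{CCMS2024}, and for semilinear heat equations between two steady states \cite{PY2005}.
Smooth ancient flows on one side of a Simons cone are studied in \cite{Park}.

\noindent Our proof belongs to the third group.
The flows that we have to classify are not known to be smooth, and the cones are not known to be strictly stable or strictly minimizing.
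We treat leaves with a slowly varying parameter as approximate solutions, compute their residual and use them as barriers.
Barriers of this kind appear in the elliptic setting in \cite{ES2024}.
They force every blow-up limit at the scale $\lambda(t)$ to be a static leaf.
Smoothness of the original flow is then inferred from the local regularity theorem.

\noindent In dimensions $9$ and higher, our argument covers the singular points of $\Sigma$ whose tangent cone has a smooth link.
We make no claim about other singular points, which can form very irregular sets \cite{Simon2023}.

\noindent The paper is organized as follows.
Section~\ref{sec:flow} introduces the flow and states the known results that we use.
In Section~\ref{sec:residual} we estimate the residual of the perturbed leaves.
Section~\ref{sec:stability} contains two stability results, one for the cone and one for the leaves.
They are combined in Section~\ref{sec:long}, where the central result, Theorem~\ref{thm:main}, and the rate of curvature growth are proved.
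Section~\ref{sec:example} gives an example on the $8$-sphere.

\section{The mean convex flow}
\label{sec:flow}

Let $N$ be a closed Riemannian manifold of dimension $n+1\ge3$.
Let $K_0\subset N$ be a compact domain whose boundary is smooth and has positive mean curvature.
We write $K_t$ for its level set flow and set
\[
M_t:=\partial K_t,\qquad K_\infty:=\bigcap_{t\ge0}K_t,\qquad \Sigma:=\partial K_\infty .
\]
We denote perimeter by $P$ and second fundamental forms by $A$.
For a smooth function $\psi(x,t)$ with $\nabla\psi\neq0$, we define the residual
\[
\cR[\psi]:=\partial_t\psi-\Delta\psi+D^2\psi\Big(\frac{\nabla\psi}{|\nabla\psi|},\frac{\nabla\psi}{|\nabla\psi|}\Big).
\]
It vanishes exactly when the level sets of $\psi$ move by mean curvature.

\begin{Theorem}[Structure of the flow]
\label{thm:known}
The following statements hold.
\begin{enumerate}[i)]
\item We have $K_{t'}\subset\operatorname{int}K_t$ for $t'>t$. The sets $M_t$ partition $K_0\setminus K_\infty$, and their space-time track is closed.
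\item The perimeter measure of $K_t$ is $\Hn\res M_t$, and $P(K_t)\le P(F)$ whenever $K_t\subset F\subset K_0$.
\item These measures form an integral Brakke flow whose support is the track.
If parabolic rescalings of it converge in an open subset of space-time to a smooth flow of multiplicity one, then on compact subsets they are eventually smooth and converge smoothly.
\item If the restriction of $\psi$ to the track has a local maximum at a point with $t>0$ and $\nabla\psi\ne0$, then $\cR[\psi]\ge0$ there.
\item If $K_\infty\neq\emptyset$, then $\Sigma$ is a stable minimal hypersurface whose singular set has dimension at most $n-7$.
Away from this set, the flow converges smoothly to $\Sigma$ as $t\to\infty$, with one sheet on each local side of $\Sigma$ that lies outside $K_\infty$.
\end{enumerate}
\end{Theorem}
\noindent For $i)$--$iii)$ see \cite[Sections 3 and 5]{White2000}, together with the bound on the singular set proved there and the local regularity theorem \cite{White2005}.
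Statement $iv)$ is the barrier characterization of weak set flows \cite{HW2023}, and $v)$ is \cite[Theorem 11.1]{White2000}.

\begin{Definition}[Conical points]
A singular point $p$ of $\Sigma$ is called conical if, in normal coordinates at $p$, the sets $r^{-1}\Sigma$ converge as $r\to0$ to a minimal cone $\bC$ with smooth link, smoothly and with multiplicity one on $\R^{n+1}\setminus\{0\}$.
\end{Definition}

\begin{Remark}
\label{rem:eight}
For $n=7$, every singular point of $\Sigma$ is conical.
Indeed, singular points are isolated and tangent cones have smooth links by \cite{SS1981}. The tangent cones have multiplicity one by the sheeting theorem of \cite{SS1981} and the strong maximum principle \cite{Ilmanen1996}, and they are unique by \cite{Simon1983}.
\end{Remark}

\noindent We fix a conical point $p$ and identify it with the origin.
The cone $\bC$ is not flat, by Allard's theorem, and its link is connected, by Frankel's theorem.
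For small $r_0$, the ball $B_{r_0}$ therefore lies in $K_0$ and $B_{r_0}\setminus\Sigma$ has two components.
Each of them is contained in $K_\infty$ or disjoint from it.
A component $U$ of the second kind is called an \emph{exterior side}.
We fix one, denote the corresponding component of $\R^{n+1}\setminus\bC$ by $E$, and set
\[
\Omega_t:=U\setminus K_t,\qquad \lambda(t):=\dist(p,\Omega_t).
\]
The open sets $\Omega_t$ increase to $U$.
Since $M_t\cap\Sigma=\emptyset$, we have $0<\lambda(t)\to0$, and $M_t\cap U$ is by itself a flow in $B_{r_0}$.

\noindent We call a set $\Omega$ \emph{inward minimizing} if removing a relatively compact piece from it never decreases its perimeter.
By Theorem~\ref{thm:known}~$ii)$, each $\Omega_t$ is inward minimizing in $B_{r_0}$.
The elementary properties of such sets are collected in Lemma~\ref{lem:inward}.
In particular, the property passes to limits, so $U$ and $E$ are inward minimizing.
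This allows us to use the following theorem of Hardt and Simon \cite{HS1985}, in the one-sided form of \cite{Liu2019}.

\begin{Theorem}[Hardt--Simon foliation]
\label{thm:HS}
Let $\bC=\partial E$ be a non-flat minimal cone with smooth link, and let $E$ be inward minimizing.
Then there is a smooth properly embedded minimal hypersurface $S\subset E$ with $\dist(0,S)=1$ that meets every ray of $E$ exactly once and transversally.
Outside a compact set, $S$ is the normal graph over $\bC$ of a positive function
\begin{align}
\label{eq:asym}
h(r\theta)=(a_1+a_2\log r)\,r^\gamma\zeta(\theta)+O(r^{\gamma-\alpha}),\qquad \alpha>0,\quad (a_1,a_2)\ne(0,0).
\end{align}
Here $\zeta>0$ is the first eigenfunction of the Jacobi operator of the link.
The exponent $\gamma$ lies in $(2-n,0)$, and $r^\gamma\zeta$ and $r^{2-n-\gamma}\zeta$ are Jacobi fields on $\bC$.
Moreover, $a_2=0$ unless $2\gamma=2-n$.
\end{Theorem}
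\noindent By Schauder estimates, (\ref{eq:asym}) may be differentiated.
The case $2\gamma>2-n$ is that of a cone which is strictly stable and strictly minimizing on the side $E$.
For the Simons cone in $\R^8$ one has $\gamma=-2$, see \cite{HS1985,Velazquez1994}.

\section{Residual estimates}
\label{sec:residual}

We define the leaf parameter $\sigma:E\to\R$ by $x\in e^{\sigma(x)}S$. Then $\sigma(x)\le\log|x|$.
Let $\nu$ be the unit normal of the leaves for which $\varphi:=x\cdot\nu$ is positive.
Since $x\cdot\nabla\sigma=1$, we have $\nabla\sigma=\nu/\varphi$.
We write $\nabla_S$ and $\Delta_S$ for the gradient and the Laplacian along the leaves, and set
\[
\cL f:=\Delta_Sf+2\nabla_S\log\varphi\cdot\nabla_Sf,\qquad \beta:=x\cdot\nabla_S\log\varphi .
\]
On the end of $S$, the function $\varphi$ equals $h-r\partial_rh$ times the cosine of the angle between the normals of $S$ and $\bC$.
Hence (\ref{eq:asym}) and homogeneity give
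\begin{align}
\label{eq:leaf}
|A|+|\nabla_S\log\varphi|\le\frac{C}{|x|},\qquad \varphi\le Ce^{\sigma},\qquad \beta(x)\to\gamma\quad\text{as } e^{-\sigma(x)}|x|\to\infty .
\end{align}

\begin{Lemma}
\label{lem:residual}
Let $f(x,t)$ be smooth. At points of $E$ where $\epsilon:=\varphi|\nabla f|\le\frac12$, we have $\nabla(\sigma+f)\ne0$ and
\[
\cR[\sigma+f]=\partial_tf-\cL f+(1-\beta)|\nabla_Sf|^2+O\Big(\epsilon\Big(|D^2f|+|\nabla f|^2+\frac{|\nabla f|}{|x|}\Big)\Big).
\]
\end{Lemma}
\begin{proof}
The direction of $\nabla(\sigma+f)$ is
\[
e=\frac{\nu+w}{\sqrt{1+|w|^2}},\qquad w:=\frac{\varphi\nabla_Sf}{1+\varphi\,\partial_\nu f}\perp\nu,\qquad |w|\le2\epsilon .
\]
As the leaves are minimal, every function $v$ satisfies $\Delta v-D^2v(\nu,\nu)=\Delta_Sv$.
Therefore $\Delta f-D^2f(e,e)=\Delta_Sf+O(\epsilon|D^2f|)$ and
\[
\Delta\sigma-D^2\sigma(e,e)=\frac{|w|^2D^2\sigma(\nu,\nu)-2D^2\sigma(\nu,w)-D^2\sigma(w,w)}{1+|w|^2}.
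\]
Euler's identity $x\cdot\nabla\varphi=\varphi$ gives $\partial_\nu\varphi=1-\beta$.
Differentiating $\nabla\sigma=\nu/\varphi$, we obtain
\[
D^2\sigma(\nu,\nu)=-\frac{1-\beta}{\varphi^2},\qquad
D^2\sigma(\nu,w)=-\frac{w\cdot\nabla_S\varphi}{\varphi^2},\qquad
|D^2\sigma(w,w)|\le\frac{|A||w|^2}{\varphi}.
\]
Inserting the definition of $w$ and using (\ref{eq:leaf}) proves the claim.
\end{proof}

\noindent The operator $\cL$ acts on radial functions at infinity like the Laplacian in dimension $n+2\gamma$.
We need different barriers according to whether this number is at least $2$ or less than $2$.

\begin{Lemma}[Barriers for slowly decaying leaves]
\label{lem:slow}
Let $2\gamma\ge2-n$. Then there are constants $c,\delta_0>0$ and a smooth function $\eta$ on $E$ with $0\le\eta\le C|x|^2$ such that, for all $R>0$ and $0<\delta\le\delta_0$,
\[
\cR\big[\sigma+\delta R^{-2}(\eta+ct)\big]<0<\cR\big[\sigma-\delta R^{-2}\eta\big]\qquad\text{in } E\cap B_R .
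\]
\end{Lemma}
\begin{proof}
By (\ref{eq:leaf}), there is $R_1$ such that $\cL|x|^2=2n+4\beta\ge3$ on $S\setminus B_{R_1}$.
Solve $\cL v=1$ with zero boundary values on a smooth compact domain of $S$ that contains $S\cap B_{4R_1}$.
For small $c\in(0,1)$, the function $4R_1^2+2cv$ is larger than $|x|^2$ for $|x|\le R_1$, and smaller than $|x|^2$ for $3R_1\le|x|\le4R_1$.
Let $\eta$ be a regularized maximum of these two functions, continued by $|x|^2$ outside $B_{3R_1}$.
The regularized maximum is convex, and its two partial derivatives are non-negative with sum one.
Hence $\cL\eta\ge2c$ on $S$.

We extend $\eta$ to $E$ homogeneously of degree two.
Then $\cL\eta\ge2c$ on $E$.
Since $\eta=|x|^2$ in a conical neighborhood of $\bC\setminus\{0\}$, we also have $|D^k\eta|\le C|x|^{2-k}$ for $k\le2$.
By Lemma~\ref{lem:residual} and $\varphi\le|x|$, the two residuals equal $\delta R^{-2}(c-\cL\eta+O(\delta))$ and $\delta R^{-2}(\cL\eta+O(\delta))$, respectively.
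\end{proof}

\begin{Lemma}[Barriers for rapidly decaying leaves]
\label{lem:fast}
Let $2\gamma<2-n$. Then there are $R_1\ge1$ and $\delta_0>0$ such that, for $0<\delta\le\delta_0$ and $g_\delta:=1-\delta\log(|x|/R_1)$,
\[
\cR[\sigma-\log g_\delta]>0\qquad\text{wherever } |x|\ge R_1 \text{ and } e^{\sigma}\le g_\delta .
\]
\end{Lemma}
\begin{proof}
Set $r:=|x|$, $f:=-\log g_\delta$ and $q:=\delta/(rg_\delta)$. Then $\partial_rf=q$ and $\partial_r^2f=q^2-q/r$.
With $\vartheta:=|\nabla_Sr|^2=1-\varphi^2/r^2$, we find
\[
\cL f=\vartheta q^2+(n-2\vartheta+2\beta)\frac qr .
\]
At the points in question, (\ref{eq:leaf}) gives $\varphi q\le C\delta$. Thus Lemma~\ref{lem:residual} yields
\[
\cR[\sigma+f]=\big(-\beta\vartheta+O(\delta)\big)q^2+\big(2\vartheta-n-2\beta+O(\delta)\big)\frac qr .
\]
These points also satisfy $e^{-\sigma}r\ge R_1$.
For large $R_1$, the number $\beta$ is therefore close to $\gamma$ and $\vartheta$ is close to $1$.
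Both coefficients are then positive for small $\delta$.
\end{proof}

\section{Stability results}
\label{sec:stability}

\subsection{Rescaled flows}

Let $t_j\to\infty$ and $r_j\to0$, and consider the rescaled sets $\Omega^j_t:=r_j^{-1}\Omega_{t_j+r_j^2t}$.
The rescaled metrics converge smoothly to the Euclidean one.
We pass to a subsequence along which the space-time closures of these sets converge to a closed set $Z$, and their space-time boundaries converge to a closed set $\cM$, both locally in the Hausdorff sense.
By Lemma~\ref{lem:inward}~$i)$ and the compactness theorem of \cite{Ilmanen1994}, we may also assume that the perimeter measures converge, for every $t\in\R$, to an integral Brakke flow $\mu_t$.
Time slices are denoted by a subscript. We record four properties of such a limit.

\begin{enumerate}[(L1)]
\item \emph{We have $\cM\subset Z\subset\overline E\times\R$, the slices $Z_t$ increase with $t$, and $Z\setminus\cM$ is open.}

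For the last claim, note that a small space-time ball around a point of $Z\setminus\cM$ eventually meets the rescaled sets but not their boundaries.

\item \emph{Let $X$ be $\cM$ or $Z$. If $\psi$ restricted to $X\cap\{t\le t_0\}$ has a local maximum at $(x_0,t_0)\in X$ and $\nabla\psi\ne0$ there, then $\cR[\psi]\ge0$ there. At a local minimum, $\cR[\psi]\le0$.}

By (L1) the point lies on $\cM$. We make the maximum strict and subtract $k\chi(t)$, where $\chi$ is smooth, non-decreasing and positive exactly for $t>t_0$.
For large $k$, this produces ordinary local maxima on $\cM$, which converge to $(x_0,t_0)$ as $k\to\infty$.
Theorem~\ref{thm:known}~$iv)$ passes to Hausdorff limits and gives $\cR[\psi]\ge k\chi'\ge0$ at these points.
For minima, replace $\psi$ by $-\psi$.

\item \emph{For every $t$ there is an inward minimizing set $\Omega'_t\subset E$ whose perimeter measure is at most $\mu_t$ and which satisfies $Z_{t'}\subset\spt\Omega'_t\subset Z_t$ for all $t'<t$.}

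Here $\spt$ denotes the support of the characteristic function.
Take an $L^1_{\mathrm{loc}}$-limit of $\Omega_t^j$ along a further subsequence.
The claims follow from Lemma~\ref{lem:inward}, lower semicontinuity of the perimeter and monotonicity in $t$.

\item \emph{Let $G_R(x):=(4\pi R^2)^{-n/2}e^{-|x|^2/(4R^2)}$ and $\Theta:=\int_{\bC}G_1\,d\Hn$. Then $\int G_R\,d\mu_t\le\Theta$ for all $t\in\R$ and $R>0$.}

To see this, fix a small $\rho>0$.
The localized monotonicity formula in a Riemannian manifold \cite{White1997} bounds the Gaussian ratio of $M_t\cap U$ at $p$ and scale $r_jR$ by the ratio at scale $\rho$ with the same space-time center.
The error tends to $0$ with $\rho$, uniformly in $j$.
By Theorem~\ref{thm:known}~$v)$ and the area bound in Lemma~\ref{lem:inward}~$i)$, the measures $\Hn\res(M_t\cap U)$ converge to $\Hn\res\Sigma$ in $B_{r_0}$ as $t\to\infty$.
We let $j\to\infty$ and then $\rho\to0$.
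\end{enumerate}

\noindent We also use a strong maximum principle, which is proved in Appendix~\ref{app:smp}.

\begin{Lemma}[Strong maximum principle]
\label{lem:smp}
Let $Q\subset\R^{n+1}$ be a connected, two-sided, smoothly embedded minimal hypersurface without boundary, not necessarily complete.
Suppose that $Z_{t_0}$ meets $Q$ and lies, near $Q$, on one closed side of it.
Then $Q\subset Z_t$ and $\mu_t\ge\Hn\res Q$ for all $t\le t_0$.
\end{Lemma}

\subsection{Stability of the cone}

\begin{Proposition}
\label{prop:dichotomy}
Exactly one of the following holds.
\begin{enumerate}[i)]
\item $Z\supset\bC\times\R$, and the rescaled flows converge smoothly to the static cone $\bC$ on $(\R^{n+1}\setminus\{0\})\times\R$.
\item $Z\subset E\times\R$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Suppose first that some slice of $Z$ meets $\bC\setminus\{0\}$. Then all later slices do.
Lemma~\ref{lem:smp} gives $\bC\subset Z_t$ and $\mu_t\ge\Hn\res\bC$ for all $t$.
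By (L4) the two measures are equal, and Theorem~\ref{thm:known}~$iii)$ yields $i)$.

Now suppose that no slice meets $\bC\setminus\{0\}$.
By (L3), it remains to show that $0\notin\spt\Omega'$ for each of the sets $\Omega'=\Omega'_t$.
The set $\spt\Omega'\cap\partial B_1$ is compact in $E$, so it lies in $\{\sigma>a\}$ for all sufficiently negative $a$.
Set $W:=B_1\cap E\cap\{\sigma<a\}$.
Then $\Omega'\cap W$ is, up to a null set, relatively compact in $B_1$. For almost every such $a$, inward minimality gives
\[
P(\Omega';W)\le\Hn\big(\Omega'\cap B_1\cap\{\sigma=a\}\big)=\int_{W\cap\partial^*\Omega'}\nu\cdot\nu'\,d\Hn ,
\]
where $\nu'$ is the inner normal of $\Omega'$.
The equality is the divergence theorem for the divergence-free unit field $\nu$ on $(\Omega'\cap W)\setminus B_\epsilon$, in the limit $\epsilon\to0$.

It follows that $\nu'=\nu$ almost everywhere on $W\cap\partial^*\Omega'$.
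Thus, locally in $W$, the characteristic function of $\Omega'$ depends only on $\sigma$.
If $\spt\Omega'$ met $W$, it would therefore contain a whole component of $e^bS\cap B_1$ for some $b<a$.
The closure of such a component meets $\partial B_1$, because $S$ is connected and unbounded. This contradicts the choice of $a$.
Hence $\Omega'\cap W$ is a null set. Since $\sigma\le\log|x|$, we conclude that $0\notin\spt\Omega'$.
\end{proof}

\begin{Corollary}[Intermediate scales]
\label{cor:neck}
For every $\epsilon>0$ there is $L>1$ with the following property.
If $t_0\ge L$ and $L\lambda(t_0)\le r\le1/L$, then in the region $\{\epsilon\le|x|\le1/\epsilon,\ |t|\le1/\epsilon\}$ the flow $r^{-1}(M_{t_0+r^2t}\cap U)$ is smooth and is a normal graph over $\bC$ with $C^3$-norm at most $\epsilon$.
\end{Corollary}
\begin{proof}
Otherwise there are counterexamples with $t_j\to\infty$, $r_j\to0$ and $\lambda(t_j)/r_j\to0$.
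Their limit satisfies $(0,0)\in Z$, so Proposition~\ref{prop:dichotomy}~$i)$ applies. This is a contradiction.
\end{proof}

\subsection{Stability of the leaves}

In this subsection we choose $r_j:=\lambda(t_j)$.
Then $\cM_0$ meets $\partial B_1$, and $Z_t\cap B_1=\emptyset$ for $t<0$.
By Proposition~\ref{prop:dichotomy} we have $Z\subset E\times\R$, so $\sigma$ is continuous on the closed set $Z$.
The following statement is the core of the argument.

\begin{Proposition}
\label{prop:attained}
For every $t_*\ge0$, the infimum $I:=\inf_{Z_{t_*}}\sigma$ is finite and is attained.
\end{Proposition}
\begin{proof}
We translate time so that $t_*=0$.
Then $\cM\cap\{t\le0\}$ is non-empty and contained in $Z_0\times(-\infty,0]$, and $Z_0$ meets $\partial B_1$.
In particular, $I\in[-\infty,0]$.
By (L1), a time-independent function with a local minimum on $Z_0$ also has a local minimum on $Z\cap\{t\le0\}$, so (L2) applies to it.

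\medskip\noindent\emph{The case $2\gamma<2-n$.}
Take $R_1$ from Lemma~\ref{lem:fast}, and let $m\le0$ be the minimum of $\sigma$ on $Z_0\cap\overline B_{R_1}$.
Suppose that $\sigma(x_0)<m$ for some $x_0\in Z_0$.
Consider $\psi:=\sigma-\log g_\delta$ on $Z_0\cap\{R_1\le|x|<R_1e^{1/\delta}\}$.
It is at least $m$ on the inner boundary and tends to $+\infty$ at the outer boundary. For small $\delta$, it is less than $m$ at $x_0$.
So it has an interior minimum, at which $e^\sigma\le g_\delta$.
This contradicts (L2) and Lemma~\ref{lem:fast}. Hence $I=m$.

\medskip\noindent\emph{The case $2\gamma\ge2-n$.} We proceed in three steps.

\noindent\emph{Step 1: The infimum is approached on large spheres.}
By (L2) and Lemma~\ref{lem:slow}, the minimum of $\sigma-\delta R^{-2}\eta$ on $Z_0\cap\overline B_R$ is attained on $\partial B_R$.
Letting $\delta\to0$, we obtain for $R\ge1$
\[
\sigma_R:=\min_{Z_0\cap\partial B_R}\sigma=\min_{Z_0\cap\overline B_R}\sigma\le0 .
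\]
Consequently $\sigma_R\to I$ as $R\to\infty$.

\noindent\emph{Step 2: An upper bound on large spheres.}
For $\Lambda\ge1$, we set
\[
b(R):=\sup\big\{\sigma(x):(x,t)\in\cM,\ |x|=R,\ -\Lambda R^2\le t\le0\big\}
\]
and claim that
\begin{align}
\label{eq:lateral}
\limsup_{R\to\infty}b(R)\le I .
\end{align}
The end of the leaf $e^aS$ is the graph of $h_a(y):=e^ah(e^{-a}y)$. We put $h_{-\infty}:=0$.
By (\ref{eq:asym}), there is $R_0$ such that
\begin{align}
\label{eq:ha}
1\le\partial_a\log h_a(y)\le n,\qquad h_a(y)\le Ch_a(y')
\end{align}
whenever $|y|,|y'|\ge R_0e^a$ and $\frac14\le|y|/|y'|\le4$.

We apply Corollary~\ref{cor:neck} with $r=R\lambda(t_j)$ and let $j\to\infty$.
For large $R$, it shows that in $\{R/8\le|x|\le8R,\ -2\Lambda R^2\le t\le0\}$ the set $\cM$ is a smooth flow, given as the graph of a function $u>0$ over $\bC$.
The scale-invariant $C^2$-norm of $u$ tends to $0$ as $R\to\infty$.
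In particular, the value of $\sigma$ at the point of $\cM_t$ above $y$ is the number $a$ with $h_a(y)=u(y,t)$, and (\ref{eq:ha}) applies up to this $a$.
It follows that $u\ge h_I$.

The part of a normal segment that lies below the graph starts outside $Z_t$ and does not meet $\cM_t$.
By (L1), it does not meet $Z_t$. This has two consequences.
First, $u$ is non-increasing in $t$.
Second, Step 1 provides a point $y_R\in\bC$ with $R/2\le|y_R|\le2R$ and $u(y_R,0)\le h_{\sigma_R}(y_R)$.

Both $u$ and $h_I$ solve the equation of graphical mean curvature flow.
After scaling by $R$, their non-negative difference solves a linear uniformly parabolic equation with bounded coefficients on a connected annulus of $\bC$.
For $R/2\le|y|\le2R$ and $-\Lambda R^2\le t\le0$, monotonicity in $t$ and the parabolic Harnack inequality give
\begin{align*}
u(y,t)-h_I(y)&\le u(y,-\Lambda R^2)-h_I(y)\le C_\Lambda\big(h_{\sigma_R}(y_R)-h_I(y_R)\big)\\
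&\le C'_\Lambda\min\{1,\sigma_R-I\}\,h_{\sigma_R}(y),
\end{align*}
where we used (\ref{eq:ha}) in the last step.
Since $h_I\le h_{\sigma_R}$, another application of (\ref{eq:ha}) shows
\[
b(R)\le\sigma_R+C'_\Lambda\min\{1,\sigma_R-I\}.
\]
The right-hand side tends to $I$, both for finite $I$ and for $I=-\infty$. This proves (\ref{eq:lateral}).

\noindent\emph{Step 3: Propagation to the interior.}
Fix $\delta\in(0,\delta_0]$ and set
\[
V(R):=\sup\big\{\sigma(x):(x,t)\in\cM,\ |x|\le R,\ -\Lambda R^2\le t\le0\big\}\le\log R .
\]
Let $(x_0,t_0)$ be admissible in this supremum. Consider
\[
\psi:=\sigma+\frac{\delta}{4R^2}\big(\eta+c(t-t_0)\big)\qquad\text{on }\cM\cap\big(\overline B_{2R}\times[t_0-\Lambda R^2,t_0]\big).
\]
By (L2) and Lemma~\ref{lem:slow}, its maximum is attained where $|x|=2R$ or $t=t_0-\Lambda R^2$. Hence
\[
\sigma(x_0)\le\max\big\{b(2R),\ V(2R)-c\delta\Lambda/4\big\}+C\delta ,
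\]
with $C$ independent of $\Lambda$ and $\delta$.
We choose $\Lambda$ such that $c\delta\Lambda/4\ge1+C\delta$, and obtain
\[
V(R)\le\max\big\{b(2R)+C\delta,\ V(2R)-1\big\}.
\]
We iterate this inequality. Since $V(2^kR)-k\le\log R-k(1-\log2)\to-\infty$, the result is
\[
V(R)\le\sup_{k\ge1}b(2^kR)+C\delta .
\]
Letting $R\to\infty$ and using (\ref{eq:lateral}), we find $\sigma\le I+C\delta$ on $\cM\cap\{t\le0\}$.
As $\delta$ is arbitrary, $\sigma\le I$ on this non-empty subset of $Z_0\times(-\infty,0]$.
Thus $I$ is finite and is attained.
\end{proof}

\begin{Theorem}[Convergence to the leaf]
\label{thm:leaf}
For every sequence $t_j\to\infty$, the flows rescaled by $r_j=\lambda(t_j)$ converge smoothly on $\R^{n+1}\times\R$ to the static flow $S$.
\end{Theorem}
\begin{proof}
Consider a subsequential limit and fix $t_*>0$. With $I$ from Proposition~\ref{prop:attained}, set $Q:=e^IS$.
Lemma~\ref{lem:smp} gives $\mu_t\ge\Hn\res Q$ for $t\le t_*$. For $t<t_*$, we define
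\[
\Phi(t):=\int G_{\sqrt{t_*-t}}\;d\big(\mu_t-\Hn\res Q\big)\ge0 .
\]
For almost every $t$, the measure $\mu_t$ is an integral varifold with mean curvature vector $H\in L^2_{\mathrm{loc}}$.
On a smooth $n$-dimensional submanifold, the mean curvature of such a varifold agrees almost everywhere with that of the submanifold \cite[Section 4]{Schaetzle2009}.
Hence $H=0$ almost everywhere on $Q$, and the tangent planes agree there as well.
Huisken's monotonicity formula therefore gives, for $t_1<t_2<t_*$,
\begin{align*}
\Big[\int G_{\sqrt{t_*-t}}\,d\mu_t\Big]_{t_1}^{t_2}
&\le-\int_{t_1}^{t_2}\!\!\int\Big|H+\frac{x^\perp}{2(t_*-t)}\Big|^2G_{\sqrt{t_*-t}}\,d\mu_t\,dt\\
&\le-\int_{t_1}^{t_2}\!\!\int_Q\Big|\frac{x^\perp}{2(t_*-t)}\Big|^2G_{\sqrt{t_*-t}}\,d\Hn\,dt
=\Big[\int_Q G_{\sqrt{t_*-t}}\,d\Hn\Big]_{t_1}^{t_2}.
\end{align*}
So $\Phi$ is non-increasing.
Since $Q$ is asymptotic to $\bC$, property (L4) implies $\Phi(t)\to0$ as $t\to-\infty$.
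Thus $\Phi\equiv0$, that is, $\mu_t=\Hn\res Q$ for $t<t_*$.

By Theorem~\ref{thm:known}~$iii)$, the convergence is smooth for $t<t_*$.
At $t=0$ the rescaled hypersurfaces have distance $1$ from the origin, so $Q=S$.
As $t_*$ and the subsequence were arbitrary, the claim follows.
\end{proof}

\section{Long-time analysis}
\label{sec:long}

\subsection{Eventual smoothness}

We can now state the central result.

\begin{Theorem}[Eventual smoothness]
\label{thm:main}
Let $K_t$ be the level set flow of a compact domain with smooth boundary of positive mean curvature in a closed Riemannian manifold $N$.
\begin{enumerate}[i)]
\item Let $p$ be a conical point of $\Sigma$. Then there are $r_1>0$ and $T<\infty$ such that the flow is smooth in $B_{r_1}(p)\times[T,\infty)$.
For each exterior side $U$ at $p$, with distance $\lambda(t)$ and leaf $S$, we have as $t\to\infty$
\[
\lambda(t)^{-1}(M_t\cap U)\to S\quad\text{in } C^\infty_{\mathrm{loc}},\qquad
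\lambda(t)\sup_{M_t\cap U\cap B_{r_1}(p)}|A|\to\max_S|A|>0 .
\]
\item Suppose that $\dim N=8$ or, more generally, that all singular points of $\Sigma$ are conical.
Then there is $T<\infty$ such that $(M_t)_{t\ge T}$ is empty or is a smooth flow of closed embedded hypersurfaces.
Its curvature stays bounded as $t\to\infty$ if and only if $\Sigma$ is smooth.
\end{enumerate}
\end{Theorem}
\begin{proof}
Near $p$, the set $M_t$ lies in the union of at most two exterior sides, so it suffices to consider one of them.
By Corollary~\ref{cor:neck}, there is $L$ such that, for $t\ge L$, the flow is smooth in $\{L\lambda(t)\le|x|\le1/L\}$ and satisfies $|A|\le C/|x|$ there.
Theorem~\ref{thm:leaf} holds for every sequence of times.
Hence the flow is also smooth in $\{|x|\le L\lambda(t)\}$ for all large $t$, and $\lambda(t)^{-1}(M_t\cap U)\to S$.
For each $L'\ge L$, we have $\lambda(t)|A|\le C/L'$ in $\{L'\lambda(t)\le|x|\le1/L\}$.
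This gives the limit of the curvature and proves $i)$ with $r_1=1/L$.

For $ii)$, recall Remark~\ref{rem:eight}.
If $K_\infty=\emptyset$, then $K_t=\emptyset$ for large $t$ by compactness.
Otherwise the singular set of $\Sigma$ is compact and discrete, hence finite.
We apply $i)$ at each of its points and Theorem~\ref{thm:known}~$v)$ elsewhere.
\end{proof}

\subsection{Rate of curvature growth}

Suppose that all singular points of $\Sigma$ are conical.
Consider the manifold of pairs formed by a regular point of $\Sigma$ and a unit normal $\nu$ pointing out of $K_\infty$.
Let $\Gamma$ be one of its components.
The ends of $\Gamma$ correspond to exterior sides at singular points, with distances $\lambda_i(t)$ and exponents $\gamma_i$.
We set
\[
J:=\Delta_\Gamma+|A|^2+\operatorname{Ric}(\nu,\nu),\qquad
\omega:=\inf\Big\{-\int_\Gamma vJv:\ v\in C_c^\infty(\Gamma),\ \int_\Gamma v^2=1\Big\}.
\]

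\begin{Theorem}[Rate]
\label{thm:rate}
If $2\gamma_i>2-n$ for every end of $\Gamma$, then for every end
\[
\lim_{t\to\infty}\frac{\log\lambda_i(t)}{t}=-\frac{\omega}{1-\gamma_i}.
\]
\end{Theorem}
\begin{proof}
We parametrize each end as a graph over its cone, with radial variable $r$, and omit the index $i$.
Let $\rho$ be a smooth positive function on $\Gamma$ that equals $r$ on the ends.

\noindent\emph{Step 1: The ground state.}
Fix $\gamma'\in(2-n-\gamma,\gamma)$ and set $v:=r^{\gamma'}\zeta$.
Then $Jv\le-cr^{-2}v$ for small $r$, with some $c>0$.
Extending these functions from the ends to a positive function on $\Gamma$ shows $\omega>-\infty$.

We exhaust $\Gamma$ by truncating the ends.
The first Dirichlet eigenvalues $\omega_k$ decrease to $\omega$.
By Harnack's inequality, the eigenfunctions $\Psi_k$, normalized at one point, subconverge to a solution $\Psi>0$ of $J\Psi=-\omega\Psi$.
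This solution satisfies $\rho|\nabla\Psi|+\rho^2|D^2\Psi|\le C\Psi$.

For small $r$, independently of $k$, we have $(J+\omega_k)v<0$. So $\Psi_k/v$ has no interior local maximum there.
It follows that the maximum of $\Psi/v$ over $\{r=r'\}$ is non-decreasing in $r'$ for small $r'$.
Every normalized blow-up limit of $\Psi$ at the singular point is therefore a positive Jacobi field on $\bC$ that is $O(r^{\gamma'})$ as $r\to0$.

Separation of variables shows that a positive Jacobi field on $\bC$ is a combination of $r^\gamma\zeta$ and $r^{2-n-\gamma}\zeta$.
Indeed, positivity bounds each higher Fourier coefficient by a multiple of the first, while a non-zero higher coefficient would dominate at $0$ or at $\infty$.
The growth bound excludes $r^{2-n-\gamma}\zeta$. We conclude that
\begin{align}
\label{eq:ground}
r\partial_r\log\Psi\to\gamma\quad\text{and}\quad\Psi=r^{\gamma+o(1)}\qquad\text{as } r\to0 .
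\end{align}

\noindent\emph{Step 2: Barriers.}
For constants $a$ and $k$, the function $w:=\Psi\rho^ae^{-(\omega+ka)t}$ satisfies
\[
Jw-\partial_tw=a(k+W_a)w,\qquad W_a:=\Delta_\Gamma\log\rho+2\nabla\log\Psi\cdot\nabla\log\rho+a|\nabla\log\rho|^2 .
\]
By (\ref{eq:ground}), we have $r^2W_a\to n-2+2\gamma+a$ on each end.
Hence we can fix $k,c>0$ such that $k+W_a\ge c\rho^{-2}$ on $\Gamma$ for all small $|a|$.

Fix a small $a\neq0$ and let $\epsilon>0$.
We choose first $L$ and then $T$ large, and define
\[
D:=\big\{(y,t)\in\Gamma\times[T,\infty):\ r(y)\ge L\lambda_i(t)\text{ if $y$ lies in the $i$-th end}\big\}.
\]
The functions $\lambda_i$ are continuous on $[T,\infty)$ by Theorem~\ref{thm:main}.
By Corollary~\ref{cor:neck} and Theorem~\ref{thm:known}~$v)$, the corresponding sheet of the flow is the graph over $D$ of a function $u>0$ with $u/\rho+|\nabla u|+\rho|D^2u|\le\epsilon$.
Since $\Gamma$ is minimal, the graph equation can be written as $\partial_tu=\widetilde Ju$, where $\widetilde J$ is a linear elliptic operator with
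\[
|(\widetilde J-J)w|\le C\epsilon\big(|D^2w|+\rho^{-1}|\nabla w|+\rho^{-2}w\big)\le C\epsilon\rho^{-2}w .
\]
If $\epsilon$ is small in terms of $|a|$, then $w$ is a strict supersolution of this equation for $a<0$, and a strict subsolution for $a>0$.

\noindent\emph{Step 3: Comparison.}
By Theorem~\ref{thm:leaf}, the functions $\lambda(t)^{-1}u(\lambda(t)\,\cdot\,,t)$ converge smoothly to $h$ near $\{r=L\}$.
By (\ref{eq:asym}) and (\ref{eq:ground}), we may therefore assume that
\[
\big|r\partial_r\log(u/w)+a\big|\le|a|/2\qquad\text{on }\{r=L\lambda(t)\}.
\]
For $a<0$, the maximum of $u/w$ on $D\cap\{t\le T'\}$ thus cannot lie on the lateral boundary, for any $T'>T$.
By Step 2, it is attained at $t=T$. Hence $u\le C_aw$ on $D$.
For $a>0$, the same argument applies to the minimum and gives $u\ge c_aw$ with $c_a>0$.

On $\{r=L\lambda(t)\}$, the function $u$ is comparable to $\lambda(t)$, while $w=\lambda(t)^{\gamma+a+o(1)}e^{-(\omega+ka)t}$.
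Taking logarithms, we obtain
\begin{align*}
\limsup_{t\to\infty}\frac{\log\lambda(t)}t&\le-\frac{\omega+ka}{1-\gamma-a}\quad\text{for }a<0,\\
\liminf_{t\to\infty}\frac{\log\lambda(t)}t&\ge-\frac{\omega+ka}{1-\gamma-a}\quad\text{for }a>0 .
\end{align*}
Letting $a\to0$ finishes the proof.
\end{proof}

\section{An example on the sphere}
\label{sec:example}

We finally show that singular limits occur, for an open set of initial domains.
The function used below is a variant of the subcalibration in \cite{DP2009}. A conformal change was used for a similar purpose in \cite{Smale1999}.

\begin{Proposition}
There are a smooth metric on $\mathbb S^8$ and a non-empty $C^2$-open set of smooth mean convex domains with the following property.
After a finite time, each of their flows is smooth and embedded.
It converges with multiplicity one to a minimal hypersurface with two Simons cone singularities, and $\max_{M_t}|A|=e^{\omega t/3+o(t)}$ with $\omega>0$.
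\end{Proposition}
\begin{proof}
We start from the metric $g_0=dr^2+f(r)^2g_{\mathbb S^7}$, $0\le r\le6$.
Here $f$ is smooth and positive on $(0,6)$, with $f=r$ on $[0,2]$ and $f=6-r$ on $[4,6]$.
On $\mathbb S^7\subset\R^4\times\R^4$ let $z:=|x'|^2-|x''|^2$. We set
\[
F:=f^{7/2}z,\qquad X:=\nabla F/|\nabla F|,\qquad \Sigma_0:=\{F=0\}.
\]
Near the two poles, $\Sigma_0$ is the Simons cone.
Write $z=\cos2\theta$, so that the volume element is a constant multiple of $f^7\sin^32\theta\,dr\,d\theta$.
In the two flat caps, a direct computation then gives
\[
\divergence X=\frac zf\cdot\frac{\frac{833}8z^2+(1-z^2)}{\big(\frac{49}4z^2+4(1-z^2)\big)^{3/2}} .
\]
Since $\divergence X$ is odd under $x'\leftrightarrow x''$, the quotient $z^{-1}\divergence X$ is smooth near $\Sigma_0\cap\{1\le r\le5\}$.

Let $\chi(r)\ge0$ be smooth, supported in $(1,5)$ and equal to $1$ on $[2,4]$.
Set $g:=e^{2v}g_0$ with $v:=k\chi z^2$.
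In this metric, the level sets of $F$ have mean curvature
\[
e^{-v}\big(\divergence X+7X\cdot\nabla v\big)=e^{-v}z\big(z^{-1}\divergence X+14k\chi\,X\cdot\nabla z+O(k|z|)\big),
\]
where the error term is supported in $\{1\le r\le5\}$.
On $\Sigma_0$ we have $X\cdot\nabla z=2/f$.
We choose $k$ large and then $\epsilon$ small, so that the last bracket is at least $c/f$ on $\{|F|\le\epsilon\}$, for some $c>0$.
Thus $\Sigma_0$ is minimal, and the domains $\{F\le a\}$ are strictly mean convex for $0<a\le\epsilon$.

Let $K_0$ be any smooth strictly mean convex domain with $\{F\le0\}\subset\operatorname{int}K_0$ and $K_0\subset\{F<\epsilon\}$.
Since $\Sigma_0$ is stationary, $\{F\le0\}$ is a static weak set flow and remains inside $K_t$, see \cite{Ilmanen1994,HW2023}.
For each $a\in(0,\epsilon)$ there is $\delta>0$ with $\cR[F+\delta t]<0$ on $\{a\le F\le\epsilon\}$.
By Theorem~\ref{thm:known}~$iv)$, the maximum of $F$ on $K_t$ therefore drops to $a$ in finite time.
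Hence $K_\infty=\{F\le0\}$ and $\Sigma=\Sigma_0$.

Differentiating the mean curvature of $\{F=a\}$ at $a=0$ shows that the normal speed $w:=\frac12f^{-5/2}$ satisfies $-Jw\ge2cf^{-2}w$.
This implies $\omega\ge2c/\max f^2>0$.
The claim follows from Theorems~\ref{thm:main} and~\ref{thm:rate} with $\gamma=-2$.
\end{proof}

\appendix
\section{Appendix}

\subsection{Inward minimizing sets}

\begin{Lemma}
\label{lem:inward}
Consider metrics on open subsets of $\R^{n+1}$ that are uniformly comparable to the Euclidean metric.
\begin{enumerate}[i)]
\item Let $\Omega$ be inward minimizing in a neighborhood of $\overline B_r(x)$.
Then $P(\Omega;B_r(x))\le Cr^n$. If $x\in\spt\Omega$, then also $|\Omega\cap B_r(x)|\ge cr^{n+1}$.
\item Let the sets $\Omega^j$ be inward minimizing for metrics that converge locally uniformly, and let $\Omega^j\to\Omega'$ in $L^1_{\mathrm{loc}}$.
Then $\Omega'$ is inward minimizing for the limit metric.
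\end{enumerate}
\end{Lemma}
\begin{proof}
Set $m(r):=|\Omega\cap B_r(x)|$.
Removing $B_r(x)$ from $\Omega$ gives $P(\Omega;B_r(x))\le Cm'(r)\le Cr^n$ for almost every $r$.
The isoperimetric inequality then yields $m^{n/(n+1)}\le Cm'$. Integration proves $i)$.

For $ii)$, let $F\subset\Omega'$ with $\Omega'\setminus F\Subset B$.
We choose the smooth bounded open set $B$ such that, along a subsequence, no perimeter is concentrated on $\partial B$ and the traces on $\partial B$ converge in $L^1$.
Replacing $\Omega^j$ by $\Omega^j\cap F$ inside $B$ and using submodularity of the perimeter, we find
\[
P(\Omega^j;B)\le P(\Omega^j\cap F;B)+o(1)\le P(\Omega^j;B)+P(F;B)-P(\Omega^j\cup F;B)+o(1).
\]
Since $\Omega^j\cup F\to\Omega'$, lower semicontinuity gives $P(\Omega';B)\le P(F;B)$.
\end{proof}

\subsection{Proof of the strong maximum principle}
\label{app:smp}

\begin{proof}[Proof of Lemma~\ref{lem:smp}]
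Let $x_0\in Q\cap Z_{t_0}$. Suppose that $x_1\in Q\setminus Z_{t_1}$ for some $t_1<t_0$.
Choose a smooth compact connected domain $D\subset Q$ that contains $x_0$ and $x_1$ in its interior, and set $J_Q:=\Delta_Q+|A|^2$.
Let $v_0$ solve $\partial_tv_0=J_Qv_0$ on $D\times[t_1,t_0]$ with zero boundary values.
As initial datum we take a non-trivial smooth bump $\ge0$ whose support lies in the interior of $D$ and is disjoint from $Z_{t_1}$.
Then $v_0(x_0,t_0)>0$.
For $k>\max_D|A|^2$ and small $\delta>0$, the function $v:=v_0-\delta e^{k(t-t_1)}$ satisfies
\[
\partial_tv<J_Qv,\qquad v(x_0,t_0)>0,\qquad v<0\ \text{ on }\partial D\times[t_1,t_0].
\]

Let $\pi$ be the normal projection onto $Q$ and $d$ the signed distance.
We work in a thin tube $\{\pi(x)\in D,\ |d|\le d_0\}$, with the sign chosen such that $d\ge0$ on $Z_{t_0}$, and hence on all earlier slices.
For small $d_0$ and then small $\epsilon$, the function $\psi:=d-\epsilon\,v(\pi(x),t)$ is positive where $Z$ meets the parabolic boundary of the tube.
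It is negative at $(x_0,t_0)$.

For a constant $K>\max_D|A|^2+1$, the function $e^{-Kt}\psi$ therefore has a negative minimum on $Z$ in the tube for $t\in[t_1,t_0]$, and this minimum is not on the parabolic boundary.
At the minimum point we have $0\le d<\epsilon v$, so $d=O(\epsilon)$.
Since $\Delta d=-|A|^2d+O(d^2)$, property (L2) gives
\[
0\ge\cR[\psi]-K\psi=\epsilon\,(J_Qv-\partial_tv)+(|A|^2-K)\psi+O(\epsilon^2).
\]
The right-hand side is positive for small $\epsilon$, which is a contradiction.
Hence $Q\subset Z_t$ for all $t\le t_0$.

By (L3), it follows that $Q\subset\spt\Omega'_t$ for $t\le t_0$, and that $\Omega'_t$ lies on one side of $Q$ near $Q$.
Lemma~\ref{lem:inward}~$i)$ shows that, at each point of $Q$, the set $\Omega'_t$ has positive lower density. Its upper density is at most $\frac12$.
So $Q$ lies in the essential boundary of $\Omega'_t$.
By Federer's theorem, the perimeter measure of $\Omega'_t$ dominates $\Hn\res Q$, and by (L3) so does $\mu_t$.
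\end{proof}

\end{document}
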